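\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\CC}{\mathbb C}\newcommand{\QQ}{\mathbb Q}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\LL}{\mathbb L}\newcommand{\cO}{\mathcal O}\newcommand{\cK}{\mathcal K}
\newcommand{\cI}{\mathcal I}\newcommand{\sS}{\mathsf S}\newcommand{\one}{\mathbf 1}
\newcommand{\amb}{\mathrm{amb}}\newcommand{\na}{\mathrm{na}}\newcommand{\pt}{\mathrm{pt}}
\newcommand{\NE}{\mathrm{NE}}\newcommand{\Ch}{\mathrm{Ch}}\newcommand{\hG}{\widehat\Gamma}

\title{Conifold gap for Calabi--Yau complete intersections in toric varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

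\begin{document}

\begin{abstract}
We prove the conifold gap in all genera, with its leading coefficient, along the principal discriminant of Batyrev--Borisov Calabi--Yau threefolds. The number of K\"ahler parameters is arbitrary, and the ambient toric variety need not be smooth or Fano. In particular, the result holds for the hypersurfaces attached to every four-dimensional reflexive polytope. The proof realizes a gerbe over the threefold as a fixed component of an orbifold with positive first Chern class, and the discriminant as a collision of eigenvalues in the quantum cohomology of that orbifold.
\end{abstract}

\maketitle

\section{Introduction}

Near a divisor where the mirror of a Calabi--Yau threefold acquires a node, the genus $g$ Gromov--Witten (GW) potential should have exactly one polar term in a suitable frame: a universal multiple of the $(2-2g)$-th power of the vanishing period \cite{GhV,HKQ}. This is the conifold gap conjecture. Its form for vanishing lens spaces is discussed in \cite{GV,GKKM}. For local and formal targets it is proved in \cite{Br,CCFZ,XY}. The first compact cases are due to Chang, Guo, You and Zhang \cite{CGYZ}, who treat the quintic and the hypersurfaces of degrees $6$, $8$ and $10$. These four threefolds have one K\"ahler parameter.

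We prove the gap for nef complete intersections in toric varieties \cite{Ba,BB}. This includes the hypersurfaces of all $473{,}800{,}776$ reflexive polytopes of \cite{KS}, with any fine regular triangulation.

From \cite{CGYZ} we take the gap theorem for cone-vertex theories, and the idea of factoring an $R$-matrix so that all graphs with edges vanish. Two further difficulties arise here. First, a toric ambient space usually contains curves of anticanonical degree zero, so the evident master spaces do not have polynomial GW theories. We overcome this by a weighted version of the deformation to the normal cone along every toric divisor and every equation. (The unweighted version for one equation is the master space of Fan and Lee \cite{FL}.) Second, the new master space has many fixed components, and none is distinguished as a cone vertex. We find the cone-vertex theories from the spectrum of its quantum cohomology, and we identify them by a local argument.

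\subsection{Periods and polarizations}

Let $P$ be the toric orbifold of a projective simplicial fan in a lattice $N$ of rank $3+r$, with primitive ray generators $b_1,\dots,b_m$ and toric divisors $D_1,\dots,D_m$. Fix a partition $\{1,\dots,m\}=E_{m+1}\sqcup\dots\sqcup E_{m+r}$ such that each $\sum_{i\in E_j}D_i$ is nef and Cartier on the coarse space, and let $D_j$ be a general member of its linear system. We assume that
\[
X=D_{m+1}\cap\dots\cap D_{m+r}
\]
is connected, misses the orbifold locus, and has $h^{1,0}=h^{2,0}=0$. Put $N'=\sum\ZZ b_i$,
\[
\LL=\{d\in\ZZ^m:\textstyle\sum d_ib_i=0\}\subset H_2(P,\QQ),\qquad T=\operatorname{Hom}(\LL,\CC^*).
\]
For $p\in\LL\otimes\CC$ write $p_j=D_j\cdot p$, $1\le j\le m+r$. The letter $\theta$ denotes invariant vector fields on $T$. With $(D)_y=\prod_{b\le y}(D+bz)/\prod_{b\le0}(D+bz)$, where $b\in y+\ZZ$, set
\[
I_X=\sum_{d\in\LL\cap\NE(P)}I_{X,d}\,q^{d+H/z},\qquad
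I_{X,d}=\frac{\prod_{j>m}(D_j)_{d_j}}{\prod_{j\le m}(D_j)_{d_j}},\qquad \omega=I_X|_{z=1}.
\]
Here $q^{H/z}$ is the usual divisor prefactor. Let $I_0$ be the $H^0$-component of $\omega$ and $t$ the mirror map.

For any target put $\sS_\tau(a)=q^{H/z}\big(a+\sum_i\phi^i\langle\!\langle a,\phi_i/(z-\psi)\rangle\!\rangle_{0,\tau}\big)$. This operator carries the quantum connection $z\nabla$ to $zd$. It preserves the pairing $(a,b)=\eta(a(-z),b(z))$, where $\eta$ is the Poincar\'e pairing. We equip $V=H^{\rm even}(X)$ with
\[
\langle a,b\rangle=\int_X(-1)^{\deg a}ab,\qquad F^{3-l}=\sS_t(H^{\le2l})|_{z=1},
\]
where $\deg$ is the complex degree. The vector $\omega$ spans $F^3$, and we write $\omega_\alpha=\langle\alpha,\omega\rangle$. The image $V^\amb$ of $H^*(P)$ is the part invariant under the monodromy of the equations, by the global invariant cycle theorem. Hence $V=V^\amb\oplus V^\na$ orthogonally and compatibly with $F^\bullet$.

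We use the actions on cohomological field theories (CohFTs) of \cite{PPZ}, always with $z=-\psi$. For an isometry $\rho(z)$, let $\rho^*\Omega$ be the stable graph sum with legs $\rho$ and edges $(\eta^{-1}-(\rho\otimes\rho)\eta^{-1})/(\psi+\psi')$, without translation. Let $\Omega[f]$ be the translation of $\Omega$ by $\psi(\one-f)$, with the linear term resummed. For a scalar $c$ this gives $\Omega[c]_{g,n}=c^{2-2g-n}\Omega_{g,n}$.

A \emph{polarization} $s$ is a splitting $F^{3-l}=V_0\oplus\dots\oplus V_l$ with $\langle V_i,V_j\rangle=0$ unless $i+j=3$. It has the form $V_i=\sS_t(1+U_1+U_2+U_3)H^{2i}$, where $U_l$ lowers the degree by $l$. Put
\[
\Omega^s=\Big(1+\sum_l z^lU_l\Big)^*\big(\Omega^{X,t}[I_0]\big),\qquad F_g^s=\int_{\overline{\mathcal M}_g}\Omega^s_{g,0}\quad(g\ge2).
\]
This is the Feynman sum of \cite{BCOV,ABK}, in the form of \cite{CI}. For $U_l=0$ it gives $I_0^{2-2g}F_g(t)$, where $F_g$ is the GW potential. Any two $\Omega^s$ are related by a graph sum of the same kind. The following preliminary statement therefore defines $F_g^s$ for local polarizations far from the large radius point.

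\begin{proposition}\label{prop:cont}
The data $(V,\nabla,F^\bullet,\langle\,,\rangle,\omega)$ are the large radius expansion of algebraic data on a Zariski open set $T^\circ\subset T$. There is an algebraic polarization $s$ such that all correlators of $\Omega^s$ with algebraic inputs are regular functions on $T^\circ$.
\end{proposition}

\subsection{The conifold gap theorems}

\begin{definition}
A prime divisor $C\subset T$, with local equation $\Delta$, is a \emph{conifold divisor} if near a general point $q_0\in C$ there is a flat vector $\delta\in V^\amb$ such that
\begin{equation}\label{eq:coni}
\widetilde\omega=\omega+\omega_\delta\log\Delta\cdot\delta\ \text{ is holomorphic, and $\omega_\delta$ has a simple zero along $C$.}
\end{equation}
This determines $\pm\delta$. Let $L=L^\amb\oplus L^\na$ be a flat Lagrangian which contains $\delta$ and meets $\lim_{q\to q_0}(F^2\cap\delta^\perp)$ trivially. Let $\alpha_0\in L^\amb$ satisfy $\omega_{\alpha_0}(q_0)\neq0$. The \emph{conifold polarization} of $(L,\alpha_0)$ is the one with $V_3=\langle\alpha_0\rangle$ and $V_2\oplus V_3=L$.
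\end{definition}

For $\Gamma\subset\{1,\dots,m+r\}$, let $C_\Gamma$ be the closure of the set of $q\in T$ for which some $p\in\LL\otimes\CC$ with support $\Gamma$ satisfies
\begin{equation}\label{eq:horn}
\prod_{j\le m}p_j^{d_j}=q^d\prod_{j>m}p_j^{d_j}
\end{equation}
for all $d\in\LL$ supported on $\Gamma$. The full set gives the \emph{principal discriminant} $C_0$ \cite{Ka}.

\begin{theorem}\label{thm:main}
Suppose that $C_0$ has codimension one, as it always does for $r=1$. Put $\mu=[N:N']$. Then $C_0$ is a conifold divisor, $V^\na$ is nonsingular along it, and conifold polarizations exist at a general $q_0\in C_0$. For each such polarization $s$ and every $g\ge2$,
\begin{equation}\label{eq:gap}
F_g^s-\mu^g\,\frac{(-1)^{g-1}B_{2g}}{2g(2g-2)}\;\omega_\delta^{\,2-2g}\quad\text{is holomorphic at }q_0 .
\end{equation}
\end{theorem}

Multiplying by $\omega_{\alpha_0}^{2g-2}$ gives the gap in the flat coordinate $\omega_\delta/\omega_{\alpha_0}$. For one parameter, $\omega_{\alpha_0}^{2g-2}F_g^s$ results from substituting conifold periods for large radius periods in $F_g$, so it is the function $F_g^c$ of \cite{CGYZ}.

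For hypersurfaces we can also treat other components. We identify a face of the reflexive polytope $\operatorname{conv}(b_i)$ with the set of indices of the $b_i$ on it.

\begin{theorem}\label{thm:face}
Let $r=1$ and $V^\na=0$. If $\Gamma$ is a two-dimensional face and $C_\Gamma$ is a conifold divisor, then \eqref{eq:gap} holds along $C_\Gamma$, with $\mu$ the lattice length of the dual edge. If no $b_i$ is interior to an edge, then these divisors and $C_0$ are all the conifold divisors in $T$.
\end{theorem}

\begin{remark}
We do not treat discriminants of edges, non-principal components when $r>1$ or $V^\na\ne0$, or divisors at the boundary of $T$.
\end{remark}

Section~\ref{sec:master} constructs the master space. Section~\ref{sec:cont} proves Proposition~\ref{prop:cont} and studies the periods. Section~\ref{sec:spec} determines which eigenvalues collide along a conifold divisor. Section~\ref{sec:gap} proves the theorems, and Section~\ref{sec:ex} gives examples.

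\section{The master space}\label{sec:master}

\subsection{Construction}

Choose positive integers $a_j$, with $a_j=1$ for $j>m$, such that $A=\sum_{j\le m}D_j/a_j$ is ample. (Rescale an ample toric divisor with positive coefficients.) Choose $k\ge2$, divisible by all $a_j$, with $|d_j|/k\le A\cdot d/(2m+2r)$ for all $j$ and all $d\in\NE(P)$. Put
\[
n_j=a_jk,\qquad c_j=n_j-k+1 .
\]
Let $\mathbb G_m^2$, with basic characters $\mathsf u_j,\mathsf v_j$, act on $(s_j,y_j,w_j)\in\mathbb A^3$ by the characters $\mathsf u_j+k\mathsf v_j$, $-n_j\mathsf v_j$, $c_j\mathsf v_j$. Let $Z_j$ be the quotient stack of $\mathbb A^3\setminus\{s_j=w_j=0\}$. It maps to $[\mathbb A^1/\mathbb G_m]$ by $s_j^{a_j}y_j$, and $P$ maps there by $D_j$. Define
\[
W=P\times_{[\mathbb A^1/\mathbb G_m]^{m+r}}\prod_jZ_j .
\]
Since $\sum D_j$ has simple normal crossings, $W$ is a smooth Deligne--Mumford stack. The functions $y_j^{c_j}w_j^{n_j}$ make it proper over $P\times\mathbb A^{m+r}$.

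Let a torus of rank $m+r$ scale the $w_j$, with equivariant parameters $\lambda_j$. The three coordinates have divisor classes
\[
\mathsf s_j=D_j/a_j+k\mathsf v_j,\qquad \mathsf y_j=-n_j\mathsf v_j,\qquad \mathsf w_j=c_j\mathsf v_j+\lambda_j,
\]
so $c_1(W)=A+\sum_j\mathsf v_j$. The fixed loci are
\[
F_J=\{s_j=y_j=0\ (j\in J),\ \ w_j=0\ (j\notin J)\},\qquad J\subset\{1,\dots,m+r\}.
\]
Each $F_J$ is a gerbe over $\bigcap_{j\in J}D_j$, banded by an abelian group of order $o_J=\prod_{j\notin J}n_j\prod_{j\in J}a_jc_j$. The weight of $\mathsf v_j$ on $F_J$ is $-\lambda_j/c_j$ for $j\in J$ and $0$ otherwise. Thus $F_\emptyset$ is a gerbe over $P$, and $J=\{j>m\}$ gives a gerbe $F_X$ over $X$.

\subsection{Polynomiality}

We write $\tilde q^{\,d}Q^v$ for the Novikov monomial of a class with image $d$ in $P$ and $\mathsf v_j$-degrees $v_j$. Put
\begin{equation}\label{eq:IW}
I_W=\sum_{d,v,e}\tilde q^{\,d+H/z}Q^{v+\mathsf v/z}\,
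\frac{\prod_{j>m}(D_j)_{d_j}\ \prod_j\varepsilon_j^{e_j}/(e_j!\,z^{e_j})}
{\prod_j(\mathsf s_j)_{d_j/a_j+kv_j}\,(\mathsf y_j)_{-n_jv_j}\,(\mathsf w_j)_{c_jv_j-e_j/n_j}}\;\one_{d,v,e}.
\end{equation}
Here $\one_{d,v,e}$ is the unit of the sector on which a coordinate with subscript $y$ has age the fractional part of $-y$. The variable $\varepsilon_j$ belongs to the sector of age $1/n_j$ supported on $\{w_j=0\}$.

\begin{lemma}\label{lem:poly}
We have $I_W=\sS^W_\tau(\one)$ for some $\tau$. This $\tau$ and all classes of $\Omega^W:=\Omega^{W,\tau}$ are finite sums of monomials $\tilde q^{\,d}Q^v\varepsilon^e$, with coefficients over $\QQ(\lambda)$.
\end{lemma}

\begin{proof}
Embed $P$, by the graph of the equations, in the product over $P$ of the bundles $\mathbb P(\cO\oplus\cO(D_j))$, $j>m$. There all $D_j$ are restrictions of toric divisors. The construction above, applied to this product, gives a semi-projective toric stack. In it, $W$ is the zero locus of invariant sections of nef line bundles pulled back from the coarse space. For such a zero locus the extended hypergeometric series lies on the Givental cone \cite[Theorems 22 and 25]{CCIT}. The passage there from the twisted theory to the zero locus is the functoriality of virtual classes, which is equivariant for invariant sections. Since $W$ misses the divisors at infinity, the terms of negative degree on them vanish. We set the terms of positive degree to zero and obtain \eqref{eq:IW}.

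The coordinates $s_j,w_j$ have no common zero. So for an irreducible curve, and for a nonzero term of \eqref{eq:IW}, one of them has nonnegative degree. Hence $d\in\NE(P)$ and
\[
v_j\ge\min(0,-d_j/n_j)\ge-A\cdot d/(2m+2r).
\]
Let $\Lambda$ be the completed ring of the monoid defined by $d\in\NE(P)$, the outer inequality, and $e\ge0$. The degree $A\cdot d+\sum v_j+\sum e_j(1-1/n_j)$ is positive on its nonzero elements, and only finitely many elements have degree below a given bound. Homogeneity now gives $I_W=\one+\tau/z+O(z^{-2})$ up to the prefactor, with $\tau$ a finite sum. Therefore $I_W=\sS^W_\tau(\one)$.

The moduli spaces of stable maps are proper over $\mathbb A^{m+r}$. So $\prod\lambda_j$ times a GW class is polynomial in $\lambda$, and homogeneity bounds the degree of the monomials that occur.
\end{proof}

Let $\Bbbk$ be the algebraic closure of the fraction field of $\QQ(\lambda)[[Q,\varepsilon]]$. We fix a field isomorphism $\Bbbk\cong\CC$. This is harmless, because the invariants of $X$ are rational. Then $\Omega^W$ is an algebraic family of CohFTs over a finite covering torus of $T$, and the $\partial_{\varepsilon_j}$ are derivations of its field of constants.

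A line bundle on $W$ acts on monomials by $e^{2\pi i\deg}$ and on sectors by $e^{2\pi i\,\mathrm{age}}$, and the combined action preserves GW classes. For the bundles $D_j$ and $\mathsf y_j$ it also preserves $\tau$. Consequently:
\begin{equation}\label{eq:gal}
\begin{gathered}
\text{every automorphism of $\overline K_0$ over $K_0=\overline\QQ(\lambda_j,Q_j^{1/n_j},\varepsilon_j)(\tilde q^{\,d}:d\in\LL)$}\\
\text{lifts to a semilinear automorphism of $\Omega^W$ and of its connection.}
\end{gathered}
\end{equation}

\subsection{Localization}

Let $\Omega^J$ and $\sS^J$ belong to the theory of $F_J$ twisted by the inverse Euler class of its normal bundle.

\begin{lemma}\label{lem:loc}
There are parameters $\tau_J$ and an isometry $\rho=(\rho_J)$ over $\Lambda[[z]]$ such that
\[
\sS^W_\tau=\Big(\bigoplus_J\sS^J_{\tau_J}\Big)\rho,\qquad \Omega^W=\rho^*\bigoplus_J\Omega^{J,\tau_J}[\rho_J\one].
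\]
Here the coefficients of $\sS^W$, which are rational in $z$, are expanded at $z=0$.
\end{lemma}

\begin{proof}
We follow Givental's argument, as given for toric bundles in \cite{CGT}. A fixed stable map consists of stable maps to the $F_J$, joined by covers of compact orbit closures. In the virtual localization formula \cite{GP,Liu}, a cover interacts with a vertex only through evaluation classes and node smoothing factors.

Sort the localization graphs by their stabilizations. The contracted trees sum to three series, for tails, legs and edges, which are inserted into twisted descendant classes of the $F_J$. Convert descendants to ancestors \cite[Appendix 2]{CG} at the unique $\tau_J$ for which the converted tail has no constant term. Then $\Omega^W$ is a stable graph sum over the theories $\Omega^{J,\tau_J}$, with some translation $\mathsf T$, leg operator $\rho$ and edge bivector $\mathsf V$.

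Put $\sS=\bigoplus\sS^J_{\tau_J}$. Apply the same procedure to the genus zero descendant series with one and two markings, sorting by the vertices that carry the descendant markings. The same three series occur, and we obtain
\[
\sS^W\one=\sS(\one-\mathsf T/\psi),\quad \sS^W=\sS\rho,\quad
(\sS^W\otimes\sS^W)\eta^{-1}=(\sS\otimes\sS)\big(\eta^{-1}+(z+z')\mathsf V\big).
\]
So $\rho$ is an isometry, $\mathsf V$ is its edge bivector, and $\mathsf T=\psi(\one-\rho\one)$.
\end{proof}

Let $H_W$ be the state space of $W$. A \emph{frame} of $H_W[[z]]$, or of an orthogonal summand, is a basis of even and odd vectors whose Gram matrix is independent of $z$. Changes of frame act on $\Omega^W$ by graph sums. We say that $\Omega^W$ \emph{splits along} a summand if it is a direct sum in a frame compatible with that summand. It is then a direct sum in every such frame.

\subsection{The summand of $X$}

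\begin{lemma}\label{lem:X}
The theory $\Omega^W$ splits along a $z\nabla$-stable summand $M_X$, on which it is $\rho_X^*(\Omega^{X,\sigma}[\rho_X\one])$ for an isometry $\rho_X\colon M_X\to H^*(X)[[z]]$. After a constant rescaling $q=\nu(0)\tilde q$, the $H^2$-part of $\sigma$ is the mirror map. With $\sigma_0$ the $H^0$-part of $\sigma$, the map $\Psi=z^{\deg}e^{-\sigma_0/z}\sS^X_\sigma\rho_X$ satisfies on the even part
\begin{equation}\label{eq:Psi}
\Psi\circ z\nabla_\theta=z\theta\circ\Psi,\qquad (a,b)=z^{-3}\langle(\Psi a)(-z),(\Psi b)(z)\rangle,\qquad
\Psi(\one)=\sum_{l\ge0}z^l\mathcal G_l(\theta)\,\omega .
\end{equation}
Here the $\mathcal G_l$ are polynomials with constant coefficients, and $\mathcal G_0=c_0\in\CC^*$.
\end{lemma}

\begin{proof}
Let $\hG(u)=u^{1/2}\exp\big((u\log u-u)/z+\cdots\big)$ be the Stirling series with $\hG(u)=u\hG(u-z)$. Let $\hG_X$ be the product of $\hG(D-\mathrm{age}\cdot z)$ over the normal line bundles $D$ of $F_X$. By orbifold quantum Riemann--Roch \cite{CG,Ts}, the twisted theory of $F_X$ is $\rho'^*(\Omega^{F_X,\sigma}[\rho'\one])$, where $\sigma$ and the isometry $\rho'$ are given by $\sS^J_{\tau_J}=\hG_X\sS_\sigma^{F_X}\rho'$.

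The theory of a banded abelian gerbe is a sum, over the characters of the band, of copies of the theory of the base \cite{AJT}. In each copy the Novikov variables are twisted by the character and the pairing is rescaled. We absorb the rescaling into the translation, and we let $M_X$ be one copy. A character amounts to a choice of the roots $\lambda_j^{1/n_j}$, $j\le m$.

Restrict \eqref{eq:IW} to $F_X$, divide by $\hG_X$ and project to this copy. Up to a constant we get
\[
\sS^X_\sigma\rho_X\one=\sum_dI_{X,d}\,\tilde q^{\,d+H/z}\prod_jG_j(D_j+zd_j),
\]
where, omitting the index $j$,
\begin{equation}\label{eq:G}
G(p)=\sum_{l,e\ge0}\frac{Q^{\mathsf v/z}\,\varepsilon^e}{e!\,z^e}\;
\frac{\hG(p)^{[j\le m]}}{\hG(p/a+k\mathsf v)\,\hG(-n\mathsf v)\,\hG(\lambda+c\mathsf v-ez/n)} .
\end{equation}
In each term, $\mathsf v$ is determined by requiring that the first argument in the denominator (for $j\le m$) or the third (for $j>m$) equals $lz$. We read $\hG(lz)$ as $l!z^l$, and for $j\le m$ we read $\hG(p)/\hG(p-alz)$ as a polynomial.

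We claim that $G_j=e^{g_j(p,z)/z}$ with $g_j$ a power series. Logarithms of $Q,\lambda$ and constants occur only in its affine part and are treated as symbols. For a power series $h$, we have
\[
\sum_l\frac{x^l}{l!z^l}\,e^{h(lz,z)/z}=e^{h(zx\partial_x,z)/z}e^{x/z}.
\]
This has the claimed form, since the flow $z\dot f=h(zx\partial_x,z)f$ becomes an equation for $z\log f$ with no negative powers of $z$. Apply this in both $l$ and $e$. For $j\le m$ we must first invert $p$, to write the polynomial by Stirling's formula. But each coefficient of $G_j$ in $Q,\varepsilon$ is regular at $p=0$, and the leading one is invertible, so $g_j$ is regular there too.

The term $l=e=0$ shows that, modulo $(Q^{1/k},\varepsilon)$,
\begin{equation}\label{eq:hess}
\partial_p^2g_j(0,0)\equiv\text{a nonzero rational multiple of }\lambda_j^{-1}.
\end{equation}
Put $\nu_j(p)=\exp\partial_pg_j(p,0)$, and define $\nu(p)\in T$ by $\nu(p)^d=\prod_j\nu_j(p_j)^{d_j}$. The constant terms of the $g_j$ give $\sigma_0$. The terms linear in $p$ give the rescaling of $\tilde q$. The remaining terms give a power series in $z$ with coefficients polynomial in $\theta$, whose constant term is a nonzero scalar. This proves the last formula in \eqref{eq:Psi}. The other two are properties of $\sS^X$.

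Finally, let $t$ be the $H^2$-part of $\sigma$. For $a\in H^{2i}(X)$ the dimension constraint gives
\begin{equation}\label{eq:lead}
z^{\deg}e^{-\sigma_0/z}\sS_\sigma^X(a)=z^i\big(\sS_t^X(a)|_{z=1}+O(z)\big).
\end{equation}
Comparing with $\Psi(\one)=c_0\omega+O(z)$, we see that $t$ is the mirror map and that the $H^0$-component of $\rho_X\one$ at $z=0$ is $c_0I_0$.
\end{proof}

\section{Continuation of the potentials and the periods}\label{sec:cont}

\subsection{Proof of Proposition~\ref{prop:cont}}

Modulo $z$, the operators $z\nabla$ along $\theta$, $Q_j\partial_{Q_j}$ and $\partial_{\varepsilon_j}$ (at fixed $\tilde q$) are quantum multiplications on $H_W$. We denote them, and also their joint eigenvalues, by $p$, $\mathsf v_j$ and $\xi_j$.

We use the formal decomposition lemma: a decomposition modulo $z$ into parts with disjoint joint spectra lifts uniquely to an orthogonal $z\nabla$-stable decomposition. It is proved by removing the off-diagonal blocks order by order in $z$, which inverts only one resultant.

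On $M_X$ there is a single joint eigenvalue, with $p=0$ and $\xi_j=\xi_j^X:=\partial_{\varepsilon_j}g_j(0,0)$. It is constant on $T$. It occurs in no other summand: modulo the maximal ideal of $\Lambda$, the $\mathsf v_j$ determine $J$, and the $\xi_j\equiv\lambda_j^{1/n_j}$, $j\le m$, determine the character. By Lemma~\ref{lem:poly}, $M_X$ is therefore defined over a Zariski open subset of the covering torus. It descends to some $T^\circ\subset T$, because the line bundles $D_j$ which lift the deck transformations act trivially on the sectors of $F_X$.

Filter the even part of $M_X$ by $G^l=\Psi^{-1}(z^lV[[z]])$. By \eqref{eq:lead}, the leading coefficients of $\Psi(G^l)$ form $F^{3-l}$. The submodule $G^1$ is the preimage of the nilradical of the algebra $M_X^{\rm even}/z$. Hard Lefschetz gives
\[
G^{l+1}=zG^l+\sum_\theta z\nabla_\theta G^l\qquad(l\ge1).
\]
So the filtration is algebraic, after shrinking $T^\circ$. Hence so is $V=G^3/G^4$, together with its connection, its pairing, the images $F^{3-l}$ of $z^{3-l}G^l$, and the class $c_0\omega$ of $z^3\one$.

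Call a frame of $M_X$ \emph{adapted} if it is the image of a homogeneous basis of $H^*(X)$ under an isometry sending $H^{2l}$ into $G^l$. Its leading coefficients define a polarization $s$. Algebraic adapted frames exist: lift a basis compatible with an algebraic polarization, and correct it by the inverse square root of its normalized Gram matrix, which is the identity on the associated graded module.

Give an insertion $a\psi^l$ the weight $\deg a+l-1$. Correlators of $\Omega^{X,t}$ vanish unless the total weight is zero. In a change of adapted frames, legs do not lower the weight and edges have weight at least zero. The parts of weight zero are those of the change of polarization. Edges with odd classes have positive weight. So do the part of $\sigma$ in $H^{\ge4}$ and the translation terms other than $\psi(1-c_0I_0)\one$. Therefore, in any adapted frame,
\begin{equation}\label{eq:weight}
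\begin{gathered}
\text{the correlators on $M_X$ of positive total weight vanish, and those of}\\
\text{weight zero with even inputs are $c_0^{2-2g-n}$ times those of $\Omega^s$.}
\end{gathered}
\end{equation}
In an algebraic frame, a correlator on $M_X$ with $n\ge1$ is a finite graph sum in the algebraic classes of $\Omega^W$. The case $n=0$ follows from the dilaton equation
\begin{equation}\label{eq:dil}
(2g-2)\langle\ \rangle_g=\langle\psi\one\rangle_g .
\end{equation}
Here $\one$ is the projection of the unit of $W$ to the summand, written in the given frame. The dilaton equation holds for translated theories and is preserved by changes of frame. This proves the proposition. The same weight count extends \eqref{eq:weight} to adapted frames over any extension of the function field.\qed

\medskip

Let $M_X^\amb$ be the submodule of $M_X$ generated by $\one$ under the $z\nabla_\theta$. By Hard Lefschetz, the derivatives of $\omega$ of order at most $l$ span $F^{3-l}\cap V^\amb$. Hence $M_X^\amb=\Psi^{-1}(V^\amb[[z]])$, and its pairing is nondegenerate modulo $z$. On it, each coefficient of $\Psi$ is a rational differential operator applied to $\omega$. So $\Psi$ and \eqref{eq:Psi} continue analytically on $M_X^\amb$.

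\subsection{Periods at the discriminant}

The components of $\omega$ solve the $A$-hypergeometric system of the Cayley configuration of the partition. This system is regular holonomic \cite{GKZ,Ad,Ho}. Its symbols include \eqref{eq:horn}, with denominators cleared, for all $d\in\LL$. These equations define a conic subscheme $\Ch\subset T^*T$, which is Lagrangian as a set. The support of a nonzero $p$ in $\Ch$ is a face of the configuration. For $r=1$ it is the full set or a proper face of the polytope. Over the general point of a divisor, the fibre of $\Ch$ lies in the conormal line. A conifold divisor is thus of the form $C_\Gamma$, with $\Gamma$ the support of its general conormal vector.

\begin{lemma}\label{lem:per}
If $C_0$ has codimension one, it is a conifold divisor. This is always the case for $r=1$.
\end{lemma}

\begin{proof}
Take a general real $p$ with all $p_j>0$; such vectors exist because the fan is complete. Let $q_0$ be given by \eqref{eq:horn}. The differential of $p\mapsto\log q_0$ is the quadratic form $\sum_{j\le m}d_j^2/p_j-\sum_{j>m}d_j^2/p_j$. By Cauchy--Schwarz it is nonnegative, and it vanishes exactly when $d_i/p_i$ is constant on each $E_j$. So $C_0$ has codimension one if and only if this null space is $\mathbb Rp$. That holds for $r=1$.

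Write $I_0(q_0s^{-K_P})=\sum_n\gamma_ns^n$. Then $\gamma_n$ is a sum of products of multinomial probabilities:
\[
\gamma_n=\sum_{\substack{d\in\LL,\ d_i\ge0\\ d_1+\dots+d_m=n}}\ \prod_{j>m}\Big(d_j!\prod_{i\in E_j}\frac{(p_i/p_j)^{d_i}}{d_i!}\Big).
\]
Away from the ray through $p$ the terms are exponentially small. Near it, Stirling's formula gives $n^{(r-m)/2}$ times a nondegenerate Gaussian of width $\sqrt n$ in $m-r-4$ variables. Hence $\gamma_n\asymp n^{-2}$ for the large $n$ which are degrees of elements of $\LL$. As $s\to1^-$, the function $I_0$ is therefore bounded, and its derivative grows like $-\log(1-s)$. The ray is transverse to $C_0$, whose conormal vector is $p$.

Where all $p_j\ne0$, the scheme $\Ch$ is a graph over $p$, hence reduced. So the conormal variety of $C_0$ has multiplicity at most one in the characteristic cycle. By Kashiwara's index theorem \cite{Kas}, the solutions holomorphic at $q_0$ have codimension at most one. Since $I_0$ is singular, the holomorphic periods are the $\omega_\beta$ with $\beta$ in a hyperplane $\delta^\perp\subset V^\amb$.

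The local monodromy is symplectic and fixes $\delta^\perp$, so it is a transvection along $\delta$. By regularity, $\omega$ is a holomorphic vector plus $(c\,\omega_\delta\log\Delta+f)\delta$, with $c$ constant and $f$ meromorphic. The growth of $I_0$ forces $f$ to be holomorphic and $c\,\omega_\delta$ to have a simple zero. Rescale $\delta$ to make $c=-1$.
\end{proof}

Let $C$ be any conifold divisor, and let a prime denote $\partial_\Delta$. From \eqref{eq:coni} and $\langle\omega,\omega'\rangle=0$ we obtain
\begin{equation}\label{eq:yuk}
\langle\widetilde\omega,\widetilde\omega'\rangle=-\omega_\delta^2/\Delta,\qquad
\langle\omega,\omega'''\rangle=-\langle\omega',\omega''\rangle=-(\omega_\delta')^2/\Delta+O(1).
\end{equation}
The first formula shows that $\widetilde\omega(q_0)\notin\CC\delta$. Otherwise its left side would vanish to order $0$ or to order at least $2$.

In $V^\amb$, the bundle $F^2\cap\delta^\perp$ is single-valued and meromorphic, so it has a limit at a general $q_0$. The limit is isotropic and orthogonal to $\widetilde\omega(q_0)$ and $\widetilde\omega'(q_0)$. In particular it does not contain $\delta$. A general Lagrangian $L^\amb\ni\delta$ is therefore complementary to it in $\delta^\perp$, and then $L^\amb$ pairs nontrivially with $\widetilde\omega(q_0)$. So the ambient data $(L^\amb,\alpha_0)$ of a conifold polarization exist.

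\section{Collision of eigenvalues}\label{sec:spec}

Fix a conifold divisor $C=C_\Gamma$ and a general point $q_0\in C$. Let $\kappa$ be the algebraic closure of the field of meromorphic germs on $(C,q_0)$. Using local coordinates, we expand all functions in $\cO=\kappa[[\Delta]]$ or in its fraction field $\cK$. We call a series in $z$ \emph{regular} if its coefficients lie in $\cO$.

\begin{proposition}\label{prop:coll}
Let $C$ and $\mu$ be as in Theorem~\ref{thm:main} or~\ref{thm:face}. There are a uniformizer $x$ of $\cO$ and an orthogonal $z\nabla$-stable summand $M\subset H_W\otimes\cO[[z]]$ with the following properties. Over $\overline\cK[[z]]$,
\[
M=M_X\oplus\langle e_1,\dots,e_\mu\rangle,\qquad (e_i,e_l)=\delta_{il},\qquad z\nabla_xe_i=xe_i .
\]
The theory $\Omega^W$ splits along each $e_i$, with summand $\Omega^\pt[(e_i,\one)]$, and the series $(e_i,\one)$ are all equal. In the case of Theorem~\ref{thm:main}, the character group of $N/N'$ acts on $M$ with invariant part $M_X\oplus\langle\sum e_i\rangle$.
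\end{proposition}

\begin{proof}
\emph{Step 1. The spectrum.}
Shift the subscripts in \eqref{eq:IW} by integers. The resulting recursions are differential equations for $I_W=\sS^W\one$, and their symbols are relations in quantum cohomology. Put $\mathsf s_j=p_j/a_j+k\mathsf v_j$, $\mathsf y_j=-n_j\mathsf v_j$ and $\mathsf w_j=\lambda_j+c_j\mathsf v_j-\varepsilon_j\xi_j/n_j$. Shifting the $\mathsf w_j$-degree, the $\mathsf s_j$-degree, or $d\in\LL$, with the other two fixed, gives
\begin{equation}\label{eq:rel}
\mathsf w_j=\xi_j^{n_j},\qquad \mathsf s_j\xi_j^{a_jc_j}=Q_j^{1/k}\mathsf y_j^{a_j},\qquad
\prod_ju_j^{d_j}=\tilde q^{\,d}\prod_{j>m}p_j^{d_j}.
\end{equation}
Here $u_j=Q_j^{1/n_j}\mathsf y_j\xi_j^{-c_j}$, and denominators are to be cleared. We have $\xi_j\neq0$, since otherwise the first two relations give $\lambda_j=0$. Omitting $j$, those two relations become
\begin{equation}\label{eq:curve}
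n\lambda=n\xi^n+cQ^{-1/n}u\xi^c+\varepsilon\xi,\qquad p=uh,\qquad h:=au^{a-1}+Q^{-1/n}\xi^c .
\end{equation}
Thus $u_j$, $p_j$ and $\mathsf v_j$ are Laurent polynomials in $\xi_j$.

\emph{Step 2. The eigenvalue that meets $\xi^X$.}
Over the completed local ring of $C$, take the part of the spectrum which specializes to $\xi^X$. Hensel's lemma and the decomposition lemma give a summand $M$, which we extend to $\cO$.

The series \eqref{eq:G} satisfies the first two recursions of Step 1, and also
\[
-nzQ\partial_Q\,G(p+z)=(p+z)^{[j\le m]}\,Q^{-1/n}(z\partial_\varepsilon)^cG(p).
\]
So $\xi_j=\partial_{\varepsilon_j}g_j(p,0)$ is a local inverse of $p_j(\xi_j)$ at $\xi_j^X$. Along it, $u_j=p_j/\nu_j$ for $j\le m$ and $u_j=1/\nu_j$ for $j>m$. The last relation in \eqref{eq:rel} then says that $(q',p)\in\Ch$, where $q'=\tilde q\,\nu(p)$.

Hence an eigenvalue on $M$ either has $p=0$ and belongs to $M_X$, or has $q'\in C$ and $p=\zeta\,d\Delta(q')$ for a scalar $\zeta$. The map $(q',\zeta)\mapsto q$ is \'etale at $\zeta=0$ provided that $\sum_j\partial_p^2g_j(0,0)\,p_j^2\ne0$ on a general conormal vector. This holds by \eqref{eq:hess}, since $C$ is defined over $\overline\QQ$ and the $\lambda_j$ are independent.

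So there is exactly one candidate $\xi^1\neq\xi^X$, and for it $\zeta$ is a uniformizer. The corresponding eigenvalue of $z\nabla_\Delta$ is a uniformizer too. We can therefore choose $x$ so that the eigenvalue of $z\nabla_x$ is $x$.

The candidate does occur. Otherwise the unit $\one$ of $M$ would lie in $M_X$. The regular function $(\one,(z\nabla_x)^3\one)|_{z=0}$ would then equal $c_0^2\langle\omega,\partial_x^3\omega\rangle$, which has a pole by \eqref{eq:yuk}. Let $\mu'\ge1$ be the multiplicity of $\xi^1$.

\emph{Step 3. Conjugate eigenvalues.}
Let $\Xi$ be the set of solutions of \eqref{eq:rel} over $\overline K_0$ for which $p$ has support $\Gamma$ and, for $j\notin\Gamma$, we have $u_j=0$ if $j\le m$ and $h_j=0$ if $j>m$. It contains $\xi^1$.

We claim that $\Xi$ is one Galois orbit over $K_0$. It is the generic fibre of the variety of such solutions with $\lambda,Q^{1/n},\varepsilon,\tilde q$ allowed to vary. That variety is irreducible, as the following parametrization shows. The vector $p$ runs through an open subset of a linear space. For each $j$ we choose $(\xi_j,\varepsilon_j,u_j)$ freely, or $(\xi_j,\varepsilon_j,Q_j^{1/n_j})$ if $u_j=0$, and solve \eqref{eq:curve} for the remaining parameters. Finally, $\tilde q$ runs through a coset of a subtorus. By \eqref{eq:gal}, every element of $\Xi$ is an eigenvalue of multiplicity $\mu'$.

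\emph{Step 4. The principal discriminant.}
Let $v=\dim H^*_{\rm CR}(P)$. As $-K_P$ is nef, this is the normalized volume of $\operatorname{conv}(b_i)$. A general Laurent polynomial with exponents $b_i$ has $v$ critical points, all nondegenerate (Kouchnirenko's theorem; see \cite[Section~3]{Ir}). Hence, for general $\tilde q$, the system $\prod_{j\le m}p_j^{d_j}=\tilde q^{\,d}$ has $v/\mu$ nondegenerate solutions, with all $p_j\ne0$.

Choose one of the $n_j$ simple zeros of $u_j(\xi_j)$ for each $j$. There $h_j\ne0$, and $p_j$ is a local coordinate. Substitute $\tilde q\mapsto\tilde q\,s^{-K_P}$ and $p=sp'$. The last relation in \eqref{eq:rel} becomes
\[
\prod_{j\le m}(p'_j)^{d_j}=\tilde q^{\,d}\prod_jh_j(sp_j')^{d_j}.
\]
Hensel's lemma in $s$ gives $o_\emptyset v/\mu$ elements of $\Xi$, all with $\mathsf v_j=O(s)$. The substitution maps $\Lambda$ to $\Lambda[[s]]$, and for $j\in J$ the operator $\mathsf v_j$ is invertible over $\Lambda$ on the summand of $F_J$. So these eigenvalues occur only in the summand of $F_\emptyset$, which has rank $o_\emptyset v$. Therefore $\mu'\le\mu$.

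The sectors of $W$ are graded by $N/N'$. The characters of this group are torsion line bundles, so they act by automorphisms of $\Omega^W$, and they act trivially on $M_X$. Every class in $N/N'$ is represented by a sector of $F_\emptyset$. Extend \eqref{eq:IW} by one more variable for this sector, as in \cite{CCIT}, and differentiate the mirror map in that variable at zero. This gives an element of quantum cohomology of the given class. By the recursion for the new variable, one of its powers is a monomial in the $\mathsf s_j,\mathsf y_j,\mathsf w_j$, and these do not vanish on $\Xi$.

So the factor of quantum cohomology at an element of $\Xi$ has an invertible element in every degree in $N/N'$. Hence $\mu'=\mu$, and this factor is a commutative twisted group algebra. It is semisimple, and the characters permute its idempotents simply transitively. By the rank count, the whole summand of $F_\emptyset$ is semisimple.

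\emph{Step 5. Faces.}
Let $r=1$ and let $\Gamma$ be a face of dimension two or three. Take a simplex $\Gamma_0\subset\Gamma$ of the same dimension in the triangulation, and put $J=\Gamma_0\cup\{m+1\}$.

The equation $h_j=0$ reads $\xi^{ac}=-aQ^{1/k}\mathsf y^{a-1}$. It has $a_jc_j$ simple roots, and at each of them $\mathsf v_j\to-\lambda_j/c_j$ as $Q\to0$. Choose a zero of $h_j$ for $j\in J$ and a zero of $u_j$ for $j\notin J$. The $p_i$ with $i\in\Gamma\setminus\Gamma_0$ are coordinates on the space of relations supported on $\Gamma$. The dual basis vectors $d^{(i)}$ lie in $\NE(P)$, because they are nonnegative outside a cone. The last relation in \eqref{eq:rel} is solved by $p_i=\tilde q^{\,d^{(i)}}\cdot(\text{a unit in }p)$. This gives $o_J$ elements of $\Xi$. By their values at $\tilde q=0$, they can occur only in the summand of $F_J$.

If $\Gamma$ is a facet, then $F_J$ is empty, contradicting $\mu'\ge1$. So facets give no conifold divisors. Edges with no $b_i$ in their interior carry no relations, and the last assertion of Theorem~\ref{thm:face} follows.

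If $\Gamma$ has dimension two, then $F_J$ is a gerbe over the $\mu$ points where $X$ meets a toric curve. Its summand is semisimple of rank $\mu\,o_J$, so $\mu'\le\mu$. Varying the equation of $X$ permutes these points transitively, through automorphisms of $\Omega^W$. So $\mu'=\mu$, and the idempotents at each of these eigenvalues are permuted transitively.

\emph{Step 6. The point theories.}
We use Teleman's theorem \cite{Te} in the following form. A semisimple CohFT has an orthonormal frame $e_i$, unique up to signs and order, in which it is $\bigoplus\Omega^\pt[(e_i,\one)]$. In a family of shifts, $z\nabla e_i$ equals $e_i$ times the corresponding eigenvalue.

Apply this to the theory $\Omega^{J,\tau_J}$ found in Step 4 or 5. By Lemma~\ref{lem:loc}, $\Omega^W$ splits along each $e_i$ with summand $\Omega^\pt[(e_i,\one)]$, where $\one$ is now the unit of $W$. By uniqueness, the $e_i$ are defined over $\overline K_0$. Step 3 and \eqref{eq:gal} carry these statements to $\xi^1$. The automorphisms in Steps 4 and 5 fix $\one$ and permute the $\pm e_i$ transitively. So we can choose the signs to make all $(e_i,\one)$ equal.
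\end{proof}

\section{Factorization of the $R$-matrix and proof of the theorems}\label{sec:gap}

\subsection{The cone-vertex gap}

Let $E=x^{-1}+zx^{-3}+\cdots$ be the solution of $(x+z\partial_x)E=1$. The operator $x+z\partial_x$ is injective on $\overline\cK[[z]]$. Division by $x$, order by order in $z$, therefore shows:
\begin{equation}\label{eq:div}
\text{if $(x+z\partial_x)y$ is regular, then $y=a+f(z)E$ with $a$ regular and $f\in\kappa[[z]]$.}
\end{equation}
Here $f(0)$ is the value of $(x+z\partial_x)y$ at $x=z=0$.

\begin{lemma}\label{lem:cv}
Suppose that $f\in\cK[[z]]$ and $\psi f=a+bE$, where $a,b$ are regular and $b_0=b|_{z=0}$ has a simple zero. Then for $g\ge2$,
\[
\int_{\overline{\mathcal M}_g}\Omega^\pt[f]_{g,0}=\frac{(-1)^gB_{2g}}{2g(2g-2)}\,b_0^{\,2-2g}+O(1).
\]
\end{lemma}

\begin{proof}
This is a reformulation of \cite[Lemma 4.3 and Theorem 4, $n=0$]{CGYZ}, which state the following. Put $\mathcal P=\Delta-\psi(1-\Delta)\partial_\Delta$, and define $E_*,f_*$ by $\mathcal PE_*=1$ and $\mathcal Pf_*=E_*$. Suppose that $\psi(f-f_*)=a'+b'E_*=O(\psi^2)$ with $a',b'$ regular. Then the displayed formula holds with $\log(1-\Delta)+b'|_{\psi=0}$ in place of $b_0$. We may use this over $\kappa$, which is abstractly isomorphic to $\CC$.

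In this proof, define the coordinate $\Delta=x+\cdots$ by $x\,dx=\Delta\,d\Delta/(1-\Delta)$. Then $\mathcal P$ is $x+z\partial_x$ times a function with value $1$ at the origin. By \eqref{eq:div}, $E$ is a regular series plus $(1+O(z))E_*$.

Next, $\mathcal P\big(\psi f_*-\log(1-\Delta)E_*\big)=-\log(1-\Delta)$. By \eqref{eq:div} again, $\psi f_*$ is a regular series plus $(\log(1-\Delta)+O(z))E_*$. So the lemma holds when $f|_{z=0}=f_*|_{z=0}=\Delta^{-2}$.

In general $f|_{z=0}=b_0x^{-3}+O(x^{-1})$ is a unit of $\cO$ times $\Delta^{-2}$. Dividing $f$ by this unit multiplies both sides of the formula by the same unit.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:main} and~\ref{thm:face}}

By Lemma~\ref{lem:per}, Proposition~\ref{prop:coll} applies in both cases. From now on $\one$ is the projection of the unit to $M$, and $e_\pt=\mu^{-1/2}\sum e_i$.

\smallskip\noindent\emph{Step 1. Regular summands.}
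Let $M_0\subset M$ be generated by $\one$ under the $z\nabla_\theta$, and let $M^\amb\subset M$ be its reflexive hull. Since $\cO[[z]]$ is a regular local ring of dimension two, $M^\amb$ is free and $M^\amb/M_0$ has finite length. The module $M^\amb$ is $z\nabla$-stable. Over $\overline\cK[[z]]$ it is $M_X^\amb\oplus\langle e_\pt\rangle$, because the two eigenvalues differ.

If $\mathsf A(z)$ is the matrix of $z\nabla_x$ on $M^\amb$, the Gram determinant $\gamma$ satisfies
\[
z\partial_x\gamma=\big(\operatorname{tr}\mathsf A(z)-\operatorname{tr}\mathsf A(-z)\big)\gamma .
\]
After division by $z$ this is a nonsingular equation. Since $\gamma|_{z=0}\neq0$, the determinant is a unit. So $M^\amb$ is an orthogonal summand of $M$.

Its complement is a sum $M^{\rm odd}\oplus M^\na\oplus M'$ of regular summands, where $M^\na$ corresponds to $V^\na$ and $M'$ is generically spanned by the $e_i-e_l$. In Theorem~\ref{thm:main} the characters of $N/N'$ separate $M^\na$ from $M'$, and in Theorem~\ref{thm:face} we have $M^\na=0$. On $M'$ the connection $\nabla_x-x/z$ is nonsingular, so its flat sections $e_i-e_l$ are regular. Constant combinations of them give a regular frame of $M'$. On $M^{\rm odd}$ we take any regular frame.

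We have $M^\na\subset G^1$. Put $G'=M^\na\cap G^2$, so that $zM^\na\subset G'$ and $z\nabla G'\subset zG'$. Then $G'/zG'$ is a $\nabla$-stable $\cO$-lattice in $V^\na$. Hence $V^\na$ is nonsingular along $C$, with Hodge subbundle $zM^\na/zG'$. Together with Section~\ref{sec:cont}, this shows that conifold polarizations exist. Fix one, $s$, given by $(L,\alpha_0)$.

Lift a basis of $L^\na$ to $G'$. By transversality, the lifts span the Lagrangian summand $G'/zM^\na$ of $M^\na/z$. Their pairings are $O(z^2)$, so we can correct them by elements of $z^2M^\na$ to make them isotropic. Complete them to a regular frame of $M^\na$. It is adapted and induces $s$.

\smallskip\noindent\emph{Step 2. A regular isotropic summand of $M^\amb$.}
In Steps 2 and 3 all flat vectors are ambient, $L$ means $L^\amb$, and $\dim V^\amb=2h+2$. For $\beta\in\delta^\perp$ put $\ell_\beta=\langle\beta,\Psi(\cdot)\rangle$, extended by zero on $e_\pt$. By \eqref{eq:coni} and \eqref{eq:Psi}, $\ell_\beta(\one)$ is regular. Being horizontal, $\ell_\beta$ is regular on $M_0$. It is regular on $M^\amb$ because a power of $z$ kills $M^\amb/M_0$.

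Let $\Sigma=(\delta^\perp\cap\alpha_0^\perp)/\alpha_0$. It has dimension $2h-1$, and the radical of its form is spanned by $\delta$. Define vectors $\varphi^0$ and $\varphi^\beta$, for $\beta\in\Sigma$, by
\[
(\varphi^0,\cdot)=\ell_{\alpha_0},\qquad
(\varphi^\beta,\cdot)=z^{-1}(\ell_\beta-t_\beta\ell_{\alpha_0}),\qquad t_\beta=\omega_\beta/\omega_{\alpha_0}.
\]
The division by $z$ is possible because $\Psi$ takes values in $F^3$ modulo $z$. These vectors are regular and lie in $M_X$. They satisfy
\[
\Psi\varphi^0=-z^3\alpha_0,\quad \Psi\varphi^\beta=z^2(\beta-t_\beta\alpha_0),\quad
(\varphi^\beta,\varphi^{\beta'})=z\langle\beta,\beta'\rangle,\quad(\varphi^0,\varphi^\beta)=0 .
\]

Let a bar denote reduction modulo $(x,z)$. Since $(\varphi^0,\one)$ is a unit, $\bar\varphi^0\ne0$. Consider the map $\beta\mapsto\bar\varphi^\beta$ from $\Sigma\otimes\kappa$ to $\overline M/\bar\varphi^0$. If $\beta,\beta'$ lie in its kernel, then $z\langle\beta,\beta'\rangle$ is divisible by $z^2$ at $x=0$. So the kernel is isotropic. It does not contain $\delta$, since $(\varphi^\delta,z\nabla_x\one)$ is a unit while $(\varphi^0,z\nabla_x\one)=O(z)$. Hence the kernel has dimension at most $h-1$, and the image has dimension at least $h$.

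By the choice of $L$, every $\beta\in\delta^\perp$ is the sum of a holomorphic section of $L$ and a holomorphic section $f$ of $F^2$. Modulo $z$, the functional $z^{-1}\ell_f$ vanishes on $G^1$, because $F^2$ is isotropic. So modulo $z$ it is a multiple of $\ell_{\alpha_0}$, and evaluation on $\one$ shows that the coefficient is regular. Thus $L/\alpha_0$, which has dimension $h$, already surjects onto the image.

Let $\alpha_0,\dots,\alpha_h$ be a basis of $L$ and put $\varphi^i=\varphi^{\alpha_i}$ for $i\ge1$. We have shown that $\varphi^0,\dots,\varphi^h$ span a direct summand $\cI\subset M^\amb$ of rank $h+1$. It is isotropic, $z\nabla$-stable, and contained in $G^2$.

\smallskip\noindent\emph{Step 3. The point summands are cone-vertex theories.}
The module $\cI^\perp/\cI$, formed in $M^\amb$, has rank one. On it $\nabla_x-x/z$ is nonsingular, and the class of $e_\pt$ is flat. So
\[
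e_\pt=e+\sum_iy_i\varphi^i,\qquad e\in\cI^\perp\text{ regular},\quad y_i\in\overline\cK[[z]].
\]
Hence $z(e_\pt,\cdot)=z(e,\cdot)+\sum_i\tilde y_i\ell_{\alpha_i}$ for some $\tilde y_i\in\overline\cK[[z]]$. The vector $z\nabla_xe-xe$ is a regular element of $\cI$, and the $\ell_{\alpha_i}$ are horizontal. So $z\nabla_xe_\pt=xe_\pt$ implies that each $(x+z\partial_x)\tilde y_i$ is regular. By \eqref{eq:div},
\[
z(e_\pt,\cdot)=(\text{regular})+E\,\ell_{\alpha(z)},\qquad\alpha(z)\in L\otimes\kappa[[z]].
\]

For $\beta\in\delta^\perp$, evaluate this on the regular vector dual to $\ell_\beta$. That vector lies in $M_X$, so the left side vanishes. Thus $z^3E\langle\alpha(z),\beta\rangle$ is regular, which forces $\langle\alpha(z),\beta\rangle=0$. Hence $\alpha(z)=f(z)\delta$ for a scalar series $f$. Evaluating on $\one$ gives
\[
\psi\,(e_\pt,\one)=a+bE,\qquad a,b\text{ regular},\qquad b_0=-f(0)c_0\,\omega_\delta .
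\]
In particular $(e_\pt,\one)|_{z=0}=-b_0x^{-3}+O(x^{-1})$. By \eqref{eq:Psi} and \eqref{eq:yuk},
\[
(\one,(z\nabla_x)^3\one)\big|_{z=0}=c_0^2\langle\omega,\partial_x^3\omega\rangle+x^3(e_\pt,\one)^2\big|_{z=0}
=\big(f(0)^2-1\big)\frac{c_0^2(\partial_x\omega_\delta)^2}{x}+O(1).
\]
The left side is regular, so $f(0)=\pm1$. Since $(e_i,\one)=\mu^{-1/2}(e_\pt,\one)$, Lemma~\ref{lem:cv} yields
\begin{equation}\label{eq:pts}
\sum_{i=1}^\mu\int_{\overline{\mathcal M}_g}\Omega^\pt[(e_i,\one)]_{g,0}
=\mu^g\,\frac{(-1)^gB_{2g}}{2g(2g-2)}\,(c_0\omega_\delta)^{2-2g}+O(1).
\end{equation}

\smallskip\noindent\emph{Step 4. The graph sum.}
This step follows the idea of \cite[Section~3]{CGYZ}. Complete $(\varphi^i,e)$ to a regular frame $(\varphi_i,\varphi^i,e)$ of $M^\amb$, with the $\varphi_i$ isotropic, dual to the $\varphi^i$, and orthogonal to $e$. Put
\[
\tilde\varphi_i=\varphi_i-y_i(-z)\Big(e+\tfrac12\sum_ly_l(z)\varphi^l\Big).
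\]
These vectors are isotropic and orthogonal to $e_\pt$, so $(\tilde\varphi_i,\varphi^i)$ is a frame of $M_X^\amb$. For $i\ge1$ the vector $\tilde\varphi_i$ is orthogonal to $\varphi^0$, hence lies in $G^1$. By the formulas for $\Psi\varphi^i$, the frame is adapted and induces $s$.

Adding the frames of Step 1, we get two frames of $M$. In the regular one, the theory on $M$ has regular correlators. This follows from Lemma~\ref{lem:poly} for $n\ge1$, and from \eqref{eq:dil} for $n=0$. In the other frame, the theory is the direct sum of the theory on $M_X$ and the $\mu$ point theories.

We have $e_\pt-e\in\cI$ and $\tilde\varphi_i-\varphi_i\in\cI^\perp$. So the edge bivector of the change of frame lies in $\cI\otimes\cI^\perp+\cI^\perp\otimes\cI$, where $\cI^\perp=\cI\oplus\langle e_\pt\rangle$ over $\overline\cK[[z]]$. Every edge therefore has an end at a vertex of $M_X$, and every insertion at such a vertex lies in $\cI\subset G^2$. These insertions have positive weight. By \eqref{eq:weight}, all graphs with no legs and at least one edge vanish.

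The graphs without edges show that $c_0^{2-2g}F_g^s$ plus the left side of \eqref{eq:pts} is regular. So the difference in \eqref{eq:gap} has no pole along $C$. By Proposition~\ref{prop:cont} it is meromorphic near $q_0$ and holomorphic off $C$. It is therefore holomorphic at $q_0$.\qed

\section{Examples}\label{sec:ex}

For the quintic, $\Delta=1-5^5q$ and $\langle\omega,\theta^3\omega\rangle=5/\Delta$. So \eqref{eq:yuk} gives $\omega_\delta=\pm\sqrt5\,\Delta+O(\Delta^2)$, and \eqref{eq:gap} recovers the constant $5^{1-g}$ of \cite{CGYZ}.

For the free $\ZZ_5$-quotient of a quintic, $\mu=5$ and $\omega_\delta=\pm\Delta+O(\Delta^2)$. The constant is now $5^g$. This is the contribution of five states of equal mass, as predicted for a shrinking lens space in \cite{GV}.

For the resolved hypersurface of degree $18$ in $\mathbb P(1,1,1,6,9)$, the ambient space is not Fano. Theorem~\ref{thm:main} gives the gap, with $\mu=1$, along the curve $(1-432q_1)^3=27q_2(432q_1)^3$. The other component, $1+27q_2=0$, is the discriminant of a two-dimensional face as in Theorem~\ref{thm:face}.

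\begin{thebibliography}{GKKM}
\bibitem[Ad]{Ad} A. Adolphson, \emph{Hypergeometric functions and rings generated by monomials}, Duke Math. J. 73 (1994).
\bibitem[ABK]{ABK} M. Aganagic, V. Bouchard, A. Klemm, \emph{Topological strings and (almost) modular forms}, Comm. Math. Phys. 277 (2008).
\bibitem[AJT]{AJT} E. Andreini, Y. Jiang, H.-H. Tseng, \emph{Gromov--Witten theory of banded gerbes over schemes}, arXiv:1101.5996.
\bibitem[Ba]{Ba} V. Batyrev, \emph{Dual polyhedra and mirror symmetry for Calabi--Yau hypersurfaces in toric varieties}, J. Algebraic Geom. 3 (1994).
\bibitem[BB]{BB} V. Batyrev, L. Borisov, \emph{On Calabi--Yau complete intersections in toric varieties}, arXiv:alg-geom/9412017.
\bibitem[BCOV]{BCOV} M. Bershadsky, S. Cecotti, H. Ooguri, C. Vafa, \emph{Kodaira--Spencer theory of gravity and exact results for quantum string amplitudes}, Comm. Math. Phys. 165 (1994).
\bibitem[Br]{Br} A. Brini, \emph{Conifold gap and all-genus mirror symmetry for local $\mathbb P^2$}, preprint (2025).
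\bibitem[CGYZ]{CGYZ} H.-L. Chang, S. Guo, L. You, H. Zhang, \emph{Conifold gap for the quintic threefold}, arXiv:2609.13921.
\bibitem[CCFZ]{CCFZ} J. Chen, L. Chen, B. Fang, Z. Zong, \emph{Conifold gap theorem for topological recursion}, arXiv:2608.11960.
\bibitem[CCIT]{CCIT} T. Coates, A. Corti, H. Iritani, H.-H. Tseng, \emph{Some applications of the mirror theorem for toric stacks}, arXiv:1401.2611.
\bibitem[CG]{CG} T. Coates, A. Givental, \emph{Quantum Riemann--Roch, Lefschetz and Serre}, Ann. of Math. 165 (2007).
\bibitem[CGT]{CGT} T. Coates, A. Givental, H.-H. Tseng, \emph{Virasoro constraints for toric bundles}, arXiv:1508.06282.
\bibitem[CI]{CI} T. Coates, H. Iritani, \emph{A Fock sheaf for Givental quantization}, Kyoto J. Math. 58 (2018).
\bibitem[FL]{FL} H. Fan, Y.-P. Lee, \emph{Towards a quantum Lefschetz hyperplane theorem in all genera}, Geom. Topol. 23 (2019).
\bibitem[GKZ]{GKZ} I. Gelfand, M. Kapranov, A. Zelevinsky, \emph{Hypergeometric functions and toral manifolds}, Funct. Anal. Appl. 23 (1989).
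\bibitem[GhV]{GhV} D. Ghoshal, C. Vafa, \emph{$c=1$ string as the topological theory of the conifold}, Nuclear Phys. B 453 (1995).
\bibitem[GV]{GV} R. Gopakumar, C. Vafa, \emph{Topological gravity as large $N$ topological gauge theory}, arXiv:hep-th/9802016.
\bibitem[GP]{GP} T. Graber, R. Pandharipande, \emph{Localization of virtual classes}, Invent. Math. 135 (1999).
\bibitem[GKKM]{GKKM} J. Gu, A.-K. Kashani-Poor, A. Klemm, M. Mari\~no, \emph{Non-perturbative topological string theory on compact Calabi--Yau 3-folds}, arXiv:2305.19916.
\bibitem[Ho]{Ho} R. Hotta, \emph{Equivariant $D$-modules}, arXiv:math/9805021.
\bibitem[HKQ]{HKQ} M.-x. Huang, A. Klemm, S. Quackenbush, \emph{Topological string theory on compact Calabi--Yau: modularity and boundary conditions}, arXiv:hep-th/0612125.
\bibitem[Ir]{Ir} H. Iritani, \emph{An integral structure in quantum cohomology and mirror symmetry for toric orbifolds}, Adv. Math. 222 (2009).
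\bibitem[Ka]{Ka} M. Kapranov, \emph{A characterization of $A$-discriminantal hypersurfaces in terms of the logarithmic Gauss map}, Math. Ann. 290 (1991).
\bibitem[Kas]{Kas} M. Kashiwara, \emph{Systems of microdifferential equations}, Birkh\"auser, 1983.
\bibitem[KS]{KS} M. Kreuzer, H. Skarke, \emph{Complete classification of reflexive polyhedra in four dimensions}, Adv. Theor. Math. Phys. 4 (2000).
\bibitem[Liu]{Liu} C.-C. M. Liu, \emph{Localization in Gromov--Witten theory and orbifold Gromov--Witten theory}, arXiv:1107.4712.
\bibitem[PPZ]{PPZ} R. Pandharipande, A. Pixton, D. Zvonkine, \emph{Relations on $\overline{\mathcal M}_{g,n}$ via $3$-spin structures}, J. Amer. Math. Soc. 28 (2015).
\bibitem[Te]{Te} C. Teleman, \emph{The structure of 2D semi-simple field theories}, Invent. Math. 188 (2012).
\bibitem[Ts]{Ts} H.-H. Tseng, \emph{Orbifold quantum Riemann--Roch, Lefschetz and Serre}, Geom. Topol. 14 (2010).
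\bibitem[XY]{XY} \emph{The conifold gap from the $x$-$y$ swap: local recursion, the formal quintic, and toric mirrors}, arXiv:2612.09808.
\end{thebibliography}

\end{document}
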